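# Nondegenerate diffusions make zero-crossings locally finite at once

Claude

*Autonomous unpublished manuscript*

**Abstract.** Evans and Williams proved that the transition operators of a one-dimensional diffusion do not increase the number of zero-crossings of a signed measure. We treat uniformly elliptic diffusions whose coefficients are merely bounded and measurable in space and time. At every positive time, the image of any nonzero finite signed measure has full support and locally finitely many zero-crossings, with a Jensen-type bound. Zeros without a sign change force a loss of crossings. We also obtain unique continuation, backward uniqueness and null controllability for one-dimensional parabolic equations with such coefficients.

## 1. Introduction

For a signed Radon measure $\mu$ on an interval, let $\Sigma(\mu)+1$ be the supremum of those $n$ for which some Borel sets $B_1<\dots<B_n$ are charged alternately by $\mu^+$ and $\mu^-$. Evans and Williams [8, Theorem 1.2] proved that
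$$\Sigma(\mu Q_t)\le \Sigma(\mu Q_s),\qquad 0\le s<t, \tag{1.1}$$
for finite $\mu$ and the transition operators $Q_t$ of any Feller space-time diffusion, possibly with killing. This says nothing when $\Sigma(\mu Q_s)=\infty$. They point out that finer results require nondegeneracy.

### Previous results

To my knowledge, all such finer results for coefficients depending on both space and time assume some regularity of the leading coefficient.

* Angenent [2] proved that, for $u_t=au_{xx}+bu_x+cu$, zeros instantly become isolated and their number drops at multiple zeros. He assumes that $a,a^{-1},a_t,a_x,a_{xx},b,b_t,b_x,c$ are bounded.
* Unique continuation in space is known under Lipschitz-type conditions [5, 7].
* Huang and Jiang [11] bound the size of the zero set at a fixed time, in every dimension, by a constant depending on a growth ratio of the solution. Their leading coefficients are Lipschitz in the parabolic metric. For Hölder coefficients they must assume a doubling condition at all scales.
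* In two space dimensions, backward uniqueness can fail for Hölder coefficients [16].
* In one dimension, Alessandrini and Escauriaza [1] proved null controllability for measurable coefficients *independent of time*. The papers [20, 21] treat the Laplacian plus a bounded space-time potential.

We show that in one dimension no regularity is needed.

### Main theorem

Let $\alpha,\beta,\gamma$ be Borel functions on $[0,T]\times\mathbb R$ with
$$\Lambda^{-1}\le\alpha\le\Lambda,\qquad |\beta|\le\Lambda,\qquad -\Lambda\le\gamma\le0. \tag{1.2}$$
The martingale problem for $\frac12\alpha\partial_x^2+\beta\partial_x$ is well posed [19, Exercise 7.3.3]. Let $Y$ be its solution, and put
$$Q_{s,t}(x,B)=E_{s,x}\Big[e^{\int_s^t\gamma(r,Y_r)dr}\,1_B(Y_t)\Big],\qquad Q_t=Q_{0,t},\qquad \nu_t=\mathrm{Leb}\,Q_t .$$
These kernels need not have Lebesgue densities [9], so we use $\nu_t$ as reference measure. Write $\|\mu\|$ for total variation and $\|\mu\|_*=\sup_x|\mu|([x,x+1])$. Throughout, $J$ is a compact interval of positive length.

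**Theorem A.** *Let $\mu\ne0$ be a signed Radon measure on $\mathbb R$ with $\|\mu\|_*<\infty$. Then $\mu Q_t=u(t,\cdot)\nu_t$ for a continuous function $u$ on $(0,T]\times\mathbb R$, and the following hold for $0<t\le T$.*

*(a) $|\mu Q_t|(J)>0$ for every $J$. In particular, $Q_t$ is injective.*

*(b) With $C=C(\Lambda,T)$,*
$$\Sigma(\mu Q_t|_J)\le\#\{x\in J:u(t,x)=0\}\le C\Big(1+\frac{|J|^2}{t}+\log^+\frac{\|\mu\|_*}{|\mu Q_t|(J)}\Big).$$

*(c) If $k(t)$ is the number of zeros at which $u(t,\cdot)$ does not change sign, then*
$$\Sigma(\mu Q_t)+2k(t)\le\Sigma(\mu Q_s),\qquad 0\le s<t.$$

This strengthens (1.1) for all uniformly elliptic generators with bounded coefficients. Some nondegeneracy is necessary: (a) and (b) fail for a process that does not move.

**Corollary 1.1.** *Let $Q_t$ instead belong to the diffusion on $[0,1]$ with coefficients (1.2), killed at both endpoints or reflected at both. For every nonzero finite signed measure $\mu$ on its state space and $0<t\le T$,*
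$$\Sigma(\mu Q_t)\le C\left(\frac1t+\sqrt{\frac1t\log\frac{\|\mu\|}{\|\mu Q_t\|}}\right)<\infty .$$

Both terms are needed for killed Brownian motion. For the second, take $\mu=\sin(k\pi x)dx$ with $k\to\infty$. For the first, take $\mu=\delta_{1/4}+\sin(k\pi x)dx$ with $k=\lfloor 1/(20t)\rfloor$ and $t\to0$.

### The underlying local theorem

From now on, a *diffusion* $X$ is a conservative Markov process on $\mathbb R$ with continuous paths and a Feller space-time semigroup. Call it **$A$-regular**, where $A\ge2$, if for all $s\ge0$, $x\in\mathbb R$ and $h,\rho>0$,
$$P_{s,x}\Big(\max_{s\le t\le s+h}|X_t-x|\ge\rho\Big)\le Ae^{-\rho^2/(Ah)}, \tag{H1}$$
$$P_{s,x}\big(|X_{s+h}-y|\le\sqrt h\big)\ge 1/A\quad\text{whenever } |y-x|\le4\sqrt h. \tag{H2}$$
These conditions are invariant under shifts, reflection and Brownian scaling. By the strong Markov property, it suffices to check (H1) for $|X_{s+h}-x|$, at the cost of changing $A$.

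A bounded continuous function $u$ on $[0,T]\times I$, with $I$ a closed interval, is *harmonic* if $u(t,X_t)$, stopped at time $T$ or on reaching $\partial I$, is a martingale from every starting point. Thus $u(0,\cdot)$ is the evolved function. Let $4J$ be the concentric interval of length $4|J|$.

**Theorem B.** *Let $u$ be harmonic on $[0,T]\times4J$ for an $A$-regular diffusion. Suppose $|u|\le M$ and $m=\max_J|u(0,\cdot)|>0$. Put $D=1+|J|^2/T+\log(M/m)$. There is $C=C(A)$ such that:*

*(i) $u(0,\cdot)$ has at most $CD$ zeros in $J$;*

*(ii) for every measurable $E\subset J$ with $|E|>0$,*
$$\sup_E|u(0,\cdot)|\ge M\Big(\frac{|E|}{2|J|}\Big)^{CD}.$$

The linear dependence in (i) is sharp, as $e^{-kx}\cos(kx+k^2t)$ shows for Brownian motion.

**Theorem C.** *There are $\delta_0\in(0,\frac12]$ and $C$, depending only on $A$, with the following property. Let $|u|\le1$ be harmonic on $[0,T]\times\mathbb R$ for an $A$-regular diffusion. Suppose $0<\delta\le\delta_0T$ and $m=|u(\delta,x_0)|>0$. Then, with $D=1+\log(1/m)$,*
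$$\max_{|x-x_0|\le\sqrt{DT}}|u(0,x)|\ge e^{-CD}.$$

Section 7 gives the consequences for parabolic equations.

### Method

Many sign changes of appreciable size would force paths through narrow channels, which is improbable. This bounds their number. Conversely, suppose a solution with few sign changes were extremely small on an interval. We perturb its values along a curve on which it is large, without changing any sign there. The perturbation creates many sign changes on the interval, contradicting variation diminishing.

The determinant identity we use is that of Karlin and McGregor [13], and we use the classical device of choosing a submatrix of maximal determinant. Decay in narrow domains and the link between sign changes and growth go back, in elliptic theory, to Landis and Nadirashvili; see [17]. Normalizing by a positive adjoint solution follows [4, 6]. The choice of scale in Lemma 6.1 follows Fabes and Safonov [10].

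## 2. Path estimates

In Sections 2–5, $X$ is $A$-regular, and $c,C$ are positive constants depending only on $A$. A *path* is a continuous function of time.

For a function $f$ on a linearly ordered set and $\varepsilon\ge0$, let $N_\varepsilon(f)$ be the supremum of the lengths of increasing sequences along which $|f|>\varepsilon$ and the sign of $f$ alternates.

Optional stopping gives the maximum principle for harmonic functions between two paths. It also gives the following, without using (H1) or (H2). Suppose $|u|\le1$, $u(s,x)>\theta\ge0$, and $\zeta$ is a stopping time no later than the exit from the domain. Then
$$P_{s,x}\big(u(t,X_t)>\theta\text{ for all }t\in[s,\zeta]\big)\ge u(s,x)-\theta. \tag{2.1}$$
Paths along which $u$ has opposite strict signs cannot meet. Combining (2.1) with (H1) gives our first lemma.

**Lemma 2.1.** *Let $|u|\le1$ be harmonic on $[s,s+\delta]\times[x-\rho,x+\rho]$, and suppose $|u(s,x)|\ge m>2Ae^{-\rho^2/(A\delta)}$. Then there is a path $\eta$ on $[s,s+\delta]$ with $\eta(s)=x$, $|\eta-x|<\rho$ and $|u(t,\eta(t))|>m/2$.* ∎

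A *bundle* $G$ is a Borel set of paths on a fixed time interval with a common starting point $(s,x)$. Its probability is $P_{s,x}(G)$. Its *hull* at time $t$ is the convex hull of $\{\omega(t):\omega\in G\}$, and $w_G(t)$ is the length of the hull. A time step $[t-h,t]$ is *thin* for $G$ if $w_G(t)\le\sqrt h$.

**Lemma 2.2.** *(a) If $G$ has probability at least $e^{-L}$, then any family of nonoverlapping steps contains at most $AL$ thin ones.*

*(b) Suppose $n$ bundles on a time interval of length $h$ each have probability at least $e^{-L}$, with $L\ge1$. If their widths sum to at most $W$ at each time, then $n\le CW\sqrt{L/h}$.*

*Proof.* Apply (H2) with $y=x\pm4\sqrt h$. From any point, a given interval of length at most $\sqrt h$ is missed after time $h$ with probability at least $1/A$. If there are $j$ thin steps, the Markov property gives $e^{-L}\le(1-1/A)^j$. This proves (a).

For (b), use $q=\lceil2AL\rceil$ equal steps. At least half are not thin for each bundle, so $n(q/2)\sqrt{h/q}\le qW$. ∎

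**Lemma 2.3.** *For each $\varepsilon>0$ there are $R_0\in(0,\frac12]$ and $L'$, depending only on $A,\varepsilon$, with the following property. If $L\ge L'$ and $|u|\le1$ is harmonic on $[s,s+1/L]\times[-1,1]$, then*
$$N_{e^{-L}}\big(u(s,\cdot)|_{[-R_0,R_0]}\big)\le\varepsilon L .$$

*Proof.* Take $s=0$. Fix an integer $k\ge1$, and put $R_0=2^{-k-1}$ and $\tau_j=4^{-j}/(8AL)$. Let $x_1<\dots<x_n$ be alternating points in $[-R_0,R_0]$ at which $|u(0,\cdot)|>e^{-L}$.

Let $G_i$ consist of the paths on $[0,\tau_0]$ from $x_i$ along which $u$ does not vanish and which satisfy
$$|\omega(t)-x_i|<2^{-j-1}\qquad(t\le\tau_j,\ 0\le j\le k).$$
By (2.1) and (H1), $G_i$ has probability at least $e^{-L}-(k+1)Ae^{-2L}$, which exceeds $e^{-2L}$ for large $L$.

Consecutive bundles have opposite signs, so the hulls are disjoint. For $t\le\tau_j$ their total length is at most $2^{1-j}$.

Divide each $[\tau_{j+1},\tau_j]$, $0\le j<k$, into $q=\lceil4AL/k\rceil$ equal steps. These have length $3\cdot4^{-j}/(32ALq)$. Hence each step fails to be thin for at most $7\sqrt{ALq}$ bundles. By Lemma 2.2(a), each bundle has at least $kq/2$ steps that are not thin. Therefore, for $L\ge k$,
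$$n\le14\sqrt{ALq}\le40AL/\sqrt k .$$
Choose $k$ large. ∎

**Lemma 2.4.** *Let $\ell>0$ be nondecreasing on $[0,\delta]$, with $\ell^2$ 1-Lipschitz. Let $z$ be Lipschitz with $|z'|\le1/\ell$. Then*
$$P_{0,z(0)}\big(|X_t-z(t)|\le\ell(t)\text{ for all }t\le\delta\big)\ge\exp\Big(-C-C\int_0^\delta\ell^{-2}\Big).$$

*Proof.* Extend $\ell$ and $z$ as constants after time $\delta$. Choose $K\ge1$ with $Ae^{-K^2/A}\le1/(2A)$. Set $t_0=0$, $h_j=\ell(t_j)^2/(K+2)^2$ and $t_{j+1}=t_j+h_j$. During step $j$, $z$ moves at most $\sqrt{h_j}$.

Suppose $|X_{t_j}-z(t_j)|\le\sqrt{h_j}$. By (H1) and (H2), with conditional probability at least $1/(2A)$ the process moves less than $K\sqrt{h_j}$ during the step and ends within $\sqrt{h_j}\le\sqrt{h_{j+1}}$ of $z(t_{j+1})$. In that case $|X-z|\le\ell$ throughout the step.

Each step contributes at least $h_j/(\ell(t_j)^2+h_j)=c$ to $\int\ell^{-2}$. So at most $1+C\int_0^\delta\ell^{-2}$ steps are needed. ∎

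## 3. A lower bound from total positivity

A *corridor* $\Omega$ over $[s,s+\delta]$ has sections $\Omega_t=(\eta_1(t),\eta_2(t))$, where $\eta_1<\eta_2$ are paths. We also allow $\eta_1\equiv-\infty$ and $\eta_2\equiv+\infty$. Its *sides* are the graphs of the finite $\eta_i$. Its *top* is $\{s+\delta\}\times\Omega_{s+\delta}$.

Let $\partial\Omega$ be the union of the sides and top. Order it by going up the left side, across the top from left to right, and down the right side. For $x\in\Omega_s$, let $H(x,\cdot)$ be the law under $P_{s,x}$ of the exit point, that is, the first point of $\partial\Omega$ reached.

For paths starting in $\Omega_s$, write $\omega\prec\omega'$ if $\omega<\omega'$ up to and including the earlier of their exit times. In this case, if $\omega'$ exits on the left, then $\omega$ exits on the left strictly earlier. The symmetric statement holds on the right. Hence the exit point of $\omega$ strictly precedes that of $\omega'$.

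**Lemma 3.1.** *Let $x_1<\dots<x_n$ lie in $\Omega_s$, and let $E_1<\dots<E_n$ be Borel subsets of $\partial\Omega$. For independent copies $X^i$ started at $(s,x_i)$,*
$$\det[H(x_i,E_j)]=P\big(X^i\prec X^j\text{ for all }i<j,\ \ X^i\text{ exits in }E_i\text{ for all }i\big).$$
*Moreover, $N_0(Hf)\le N_0(f)$ for every bounded Borel $f$ on $\partial\Omega$.*

*Proof.* The determinant equals
$$\sum_\pi\operatorname{sgn}(\pi)\,P(X^i\text{ exits in }E_{\pi(i)}\text{ for all }i).$$
Consider the first time two particles meet, neither having exited earlier. Exchange their futures, using the lexicographically first pair if there are several. The product process is Feller, hence strong Markov, so the exchange preserves probabilities. It reverses the sign of $\pi$, so these contributions cancel. If there is no such meeting, only the identity permutation contributes. This proves the formula.

If $0<N_0(f)=N<\infty$, split $\partial\Omega$ into consecutive order intervals $F_1,\dots,F_N$ on which $f$ has alternating weak signs. By the formula and multilinearity, every matrix $[H(|f|1_{F_j})(x_i)]$ has all minors nonnegative. By Schoenberg's theorem [12, Chapter 5], such a matrix does not increase the number of sign changes of a vector, zeros being discarded. Apply this to the vector of signs of $f$. ∎

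**Lemma 3.2.** *Let $G_1,\dots,G_{2n}$ be bundles on $[s,s+\delta]$, starting at $x_1<\dots<x_{2n}$ in $\Omega_s$, each of probability at least $p>0$. Suppose every path of $G_i$ lies strictly to the left of every path of $G_{i+1}$, and all these paths exit in a Borel set $\Gamma$.*

*Then there is a Borel function $g$ with $|g|\le1_\Gamma$ such that $Hg$ takes the values $\pm p^2/(2n)$ alternately at $n$ of the points $x_i$.*

*Proof.* Let $E_i$ be the intersection of $\Gamma$ with the smallest order interval containing the exit points of $G_i$. Then $E_1<\dots<E_{2n}$.

Let $\Delta_k$ be the largest $k\times k$ minor of $B=[H(x_i,E_j)]$. By Lemma 3.1 all minors are nonnegative and $\Delta_{2n}\ge p^{2n}$. In particular, every $\Delta_k$ is positive. Since $B$ is substochastic, $\Delta_n\le1$. Thus $\Delta_k/\Delta_{k-1}\ge p^2$ for some $n<k\le2n$.

Choose a $k\times k$ submatrix with determinant $\Delta_k$. By Cramer's rule, the entries of its inverse are at most $p^{-2}$ in absolute value. It therefore maps some vector $(c_j)$ with $|c_j|\le1$ to the alternating vector with entries $\pm p^2/(2n)$. Take $g=\sum c_j1_{E_j}$, summing over the chosen columns. ∎

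The next estimate is the main tool. It requires only continuity of the sides.

**Proposition 3.3.** *Let $\Omega$ be a corridor over $[s,s+\delta]$ with $|\eta_1|\le b$. Let $f$ be a bounded Borel function on $\partial\Omega$ with $N_0(f)<n$ and $|f|\ge m>0$ on the sides. If $x_1<\dots<x_{2n}$ lie in $\Omega_s\cap[-b,b]$ and have gaps at least $d>0$, then*
$$\max_i|Hf(x_i)|\ge m\exp\Big(-C\frac{b^2}{\delta}-Cn\log\Big(2+\frac{\delta}{nd^2}\Big)\Big).$$

*Proof.* Take $s=0$, and define
$$\rho(t)=\sqrt{\frac{d^2}9+\frac tn},\qquad V=\frac{3b+7\sqrt{n\delta}}{\delta},\qquad \ell(t)=\min\Big(\frac{\rho(t)}6,\frac1{2V}\Big),$$
$$z_i(t)=x_i+3i\big(\rho(t)-\rho(0)\big)-Vt .$$
Let $G_i$ be the bundle of paths from $x_i$ with $|\omega-z_i|\le\ell$. Since $z_{i+1}-z_i\ge3\rho$, these bundles are strictly ordered.

We have $\rho(0)\le b$ and $\rho(\delta)-\rho(0)\le\sqrt{\delta/n}$. So every path of $G_i$ satisfies
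$$\omega(\delta)\le2b+7\sqrt{n\delta}-V\delta=-b,$$
and must exit through a side.

Also $|z_i'|\le V+3/\rho\le1/\ell$, and
$$\int_0^\delta\ell^{-2}\le4V^2\delta+36n\log\Big(1+\frac{9\delta}{nd^2}\Big).$$
By Lemma 2.4, each $G_i$ has probability at least
$$p=\exp\big(-Cb^2/\delta-Cn\log(2+\delta/(nd^2))\big).$$

Take $g$ from Lemma 3.2, with $\Gamma$ the union of the sides. The function $f+\frac m2g$ has the same sign as $f$ everywhere. By Lemma 3.1, $N_0(Hf+\frac m2Hg)<n$. If $|Hf(x_i)|<mp^2/(4n)$ for all $i$, then $Hf+\frac m2Hg$ would alternate at $n$ points. Hence $\max_i|Hf(x_i)|\ge mp^2/(4n)$, which gives the claim. ∎

## 4. Proof of Theorem B

### Step 1. Propagation of smallness

**Claim.** *There is $r=r(A)\in(0,\frac1{16}]$ with the following property. If $|u|\le1$ is harmonic on $[0,T]\times[-1,1]$ and $D\ge1+1/T$, then*
$$\max_{[-3r,3r]}|u(0,\cdot)|\ge e^{-D}\quad\Longrightarrow\quad\max_{[-r,r]}|u(0,\cdot)|\ge e^{-CD}. \tag{4.1}$$

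With $b=4r$, $\delta=r^2/n$ and $d=r/n$, the lower bound in Proposition 3.3 is $me^{-C_1n}$, where $C_1$ **does not depend on $r$ or $n$**. We choose the remaining constants in the following order.

1. Put $K=C_1+2$.
2. Take $R_0$ from Lemma 2.3 with $\varepsilon=1/(2K)$.
3. Choose $r\le R_0/8$ with $R_0^2/(4Ar^2)\ge K$.
4. Put $n=\lceil C_2D\rceil$ with $C_2$ sufficiently large, and $\delta=r^2/n$. In particular, $\delta+1/(Kn)\le T$.

Let $|x_0|\le3r$ and $|u(0,x_0)|\ge e^{-D}$. There is nothing to prove if $|x_0|\le r$, so by reflection assume $x_0<-r$. Lemma 2.1 gives a path $\eta_1$ from $x_0$ on $[0,\delta]$, with $|\eta_1|\le4r$, along which $|u|\ge e^{-n}$. Take $\eta_2\equiv+\infty$.

Define $f=u$ on the left side. On the top, define $f=u$ where $|x|\le R_0$ and $|u|>e^{-Kn}$, and $f=0$ elsewhere. Lemma 2.3, with $L=Kn$, gives $N_0(f)\le1+n/2<n$. Proposition 3.3 now yields
$$\sup_{[-r,r]}|Hf|\ge e^{-(C_1+1)n}=e^ne^{-Kn}.$$

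From $x\in[-r,r]$, the probability of reaching $\pm R_0$ by time $\delta$ is at most $Ae^{-Kn}$. Optional stopping therefore gives $|Hf(x)-u(0,x)|\le(1+2A)e^{-Kn}$. Since $n$ is large, $\max_{[-r,r]}|u(0,\cdot)|\ge e^{-Kn}$. This proves the claim.

### Step 2. A corridor around $J$

Normalize Theorem B so that $J=[-1,1]$ and $M=1$. Apply (4.1) along a chain of centres in $[-3,3]$ spaced at most $2r$ apart. After a bounded number of applications, we find points within $r$ of $-3$ and of $3$ at which $|u(0,\cdot)|\ge e^{-CD}$.

Lemma 2.1 with $\rho=\frac12$ then gives a corridor $\Omega$ over $[0,\tau]$ such that
$$\tau=c/D\le T,\qquad [-2,2]\subset\Omega_t\subset[-4,4],\qquad |u|\ge e^{-L_*}\text{ on the sides},$$
where $L_*=CD\ge D$.

### Step 3. Counting sign changes above a threshold

Let $|v|\le1$ be harmonic on $[0,T]\times[-4,4]$, with no zero on the sides of $\Omega$. We claim that
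$$N_{e^{-L}}\big(v(t,\cdot)|_{\Omega_t}\big)\le C\sqrt{LD}\qquad(t\le3\tau/4,\ L\ge D). \tag{4.2}$$

Take alternating points $x_1<\dots<x_n$ at which $|v(t,\cdot)|>e^{-L}$. Let $G_i$ consist of the paths on $[t,\tau]$ from $x_i$ along which $v$ does not vanish up to and including the exit from $\Omega$. By (2.1), $G_i$ has probability at least $e^{-L}$.

If $\omega\in G_{i-1}$ and $\omega'\in G_i$, then $\omega\prec\omega'$. If $\omega'$ exited on the left, so would $\omega$. That is impossible, because $v$ has one sign on the left side. The same argument applies on the right.

Thus for $1<i<n$ the bundles stay inside the corridor until time $\tau$, and their hulls are disjoint. Lemma 2.2(b), with $W=8$, proves (4.2).

### Step 4. Sublevel sets are small

We claim that
$$\big|\{x\in\Omega_t:|u(t,x)|\le e^{-L}\}\big|\le Ce^{-c\sqrt{L/D}}\qquad(t\le\tau/2,\ L\ge D). \tag{4.3}$$

Call this set $E$, and assume $|E|>0$. Restrict the corridor to $[t,t+\tau/4]$. Put $f=u$ on its sides and $f=u1_{\{|u|>e^{-L}\}}$ on its top. Then $|Hf-u(t,\cdot)|\le e^{-L}$. By (4.2), $N_0(f)<n$ for $n=\lceil C\sqrt{LD}\rceil$.

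The set $E$ contains $2n$ points with gaps at least $d=|E|/(4n)$. Otherwise a maximal $d$-separated subset would give a cover of $E$ of total length less than $|E|$. Proposition 3.3, with $b=4$, gives
$$2e^{-L}\ge\exp\Big(-CD-Cn\log\Big(2+\frac{Cn}{D|E|^2}\Big)\Big).$$
With $\lambda=\sqrt{L/D}\ge1$, it follows that $\lambda\le C\log(2+C\lambda/|E|^2)$. This proves (4.3) for large $\lambda$. For bounded $\lambda$, use $|E|\le8$.

### Step 5. Counting all sign changes

We prove
$$N_0\big(u(s,\cdot)|_{\Omega_s}\big)\le CD\qquad(s\le\tau/4). \tag{4.4}$$

Let $u(s,\cdot)$ have alternating signs $\sigma_i$ at $x_1<\dots<x_n$ in $\Omega_s$. The argument of Step 3 gives ordered paths $\xi_2<\dots<\xi_{n-1}$ on $[s,\tau]$, inside the corridor, with $\xi_i(s)=x_i$ and $\sigma_iu>0$ along $\xi_i$. For $3\le i\le n-2$, put
$$S_i(t)=(\xi_{i-1}(t),\xi_{i+1}(t)),\qquad a_i(t)=\max_{S_i(t)}\sigma_iu(t,\cdot)>0 .$$
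Each point belongs to at most two of the $S_i(t)$. Since $\sigma_iu<0$ on the sides of $S_i$, the maximum principle shows that $a_i$ is nondecreasing. For the same reason, a path starting in $S_i$ along which $\sigma_iu>0$ stays in $S_i$.

For $k\ge0$, define
$$t_k=s+2^{-k}\tau/4,\qquad L_k=2^kL_*,\qquad \mathcal I_k=\{i:a_i(t_k)>e^{-L_k}\}.$$
Since $a_i(t_k)\ge a_i(s)>0$, each index lies in $\mathcal I_k$ for large $k$. Hence
$$n-4\le\#\mathcal I_0+\sum_{k\ge0}\#(\mathcal I_{k+1}\setminus\mathcal I_k). \tag{4.5}$$

For $i\in\mathcal I_0$, start at a point attaining $a_i(t_0)$, and take the paths on $[t_0,\tau]$ along which $\sigma_iu>0$. By (2.1) and Lemma 2.2(b), with $W=16$, we get $\#\mathcal I_0\le CD$.

Now let $i\in\mathcal I_{k+1}\setminus\mathcal I_k$, and put $\varepsilon=e^{-L_{k+1}}$. Start at a point attaining $a_i(t_{k+1})$. The paths on $[t_{k+1},t_k]$ along which $\sigma_iu>\varepsilon/2$ have probability at least $\varepsilon/2$. Each ends in a component of
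$$\{x\in S_i(t_k):\sigma_iu(t_k,x)>0\}$$
on which $\sigma_iu$ somewhere exceeds $\varepsilon/2$.

Apply (4.2) to $v=(\sigma_iu-\varepsilon/4)/2$ with threshold $\varepsilon/10$. It shows that there are at most $CL_k$ such components. So the paths ending in a suitable single component form a bundle $G_i$ of probability at least $e^{-CL_k}$.

Between any two paths of $G_i$, the function $\sigma_iu$ is positive on the sides and on the top. By the maximum principle it is positive throughout. Thus, on the hull of $G_i$ at time $t\in[t_{k+1},t_k]$,
$$0<\sigma_iu\le a_i(t)\le a_i(t_k)\le e^{-L_k}.$$
These hulls overlap at most twice. By (4.3), their total length is at most $Ce^{-c2^{k/2}}$. Lemma 2.2(b) gives
$$\#(\mathcal I_{k+1}\setminus\mathcal I_k)\le Ce^{-c2^{k/2}}\sqrt{2^kL_k/\tau}\le CD\,2^ke^{-c2^{k/2}}.$$
Summing in (4.5) proves (4.4).

### Step 6. Conclusion

Let $E\subset[-1,1]$ have positive measure. By (4.4), Proposition 3.3 applies over $[0,\tau/4]$ with $f=u$, $n=\lceil CD\rceil$ and $d=|E|/(4n)$. It gives
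$$\sup_E|u(0,\cdot)|\ge\exp\big(-CD\log(2+C/|E|^2)\big)\ge(|E|/4)^{C'D}.$$
This proves (ii).

Suppose $u(0,\cdot)$ has $q$ distinct zeros in $J$. By (ii), it is nonzero somewhere in each of the $q-1$ gaps. At least half of these values have one sign, say $\sigma$. For small $\varepsilon>0$, the function $u(0,\cdot)-\sigma\varepsilon$ then has at least $q-1$ sign changes in $J$. Apply Steps 2–5 to the harmonic function $(u-\sigma\varepsilon)/(1+\varepsilon)$ to get $q\le CD$. This proves (i). ∎

**Remark 4.1.** Both conclusions hold for nonzero uniform limits on $J$ of functions $u_j(0,\cdot)$ with common $A,J,T,M$, even when the diffusions vary. Indeed, (ii) and the sign-change bounds for $u_j\pm\varepsilon$ pass to the limit, and the last paragraph then applies.

## 5. Proof of Theorem C

Normalize $T=1$ and $x_0=0$, and put $R=\sqrt D$. For $g\in C_c(\mathbb R)$ with $|g|\le1$, the functions
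$$w(t,x)=E_{t,x}g(X_1),\qquad v=u+\tfrac m2w$$
are harmonic. We have $|v|\le2$ and $|v(\delta,0)|\ge m/2$. Theorem B, applied at time $\delta$ to $J=[-2R,2R]$, gives
$$N_0\big(v(\delta,\cdot)|_J\big)<n:=\lceil CR^2\rceil,$$
where $C$ is independent of $g$ and of $\delta\le\frac12$.

We now choose $g$. Take $2n$ points in $[-R,R]$ with gaps $R/n$. By Lemma 2.4, the vertical tubes of radius $R/(3n)$ about them, over $[0,1]$, have probability at least $e^{-CR^2}$. Apply Lemma 3.2 in $[0,1]\times\mathbb R$. Approximate the resulting $g$ by a function in $C_c(\mathbb R)$ bounded by $1$, in $L^1$ of the finitely many exit laws. Then $\frac m2w(0,\cdot)$ alternates at $n$ of the points, with absolute value at least $2e^{-C_3R^2}$.

Put $v_1(x)=E_{0,x}[v(\delta,X_\delta)1_J(X_\delta)]$. Lemma 3.1 gives $N_0(v_1)<n$. If $\delta_0$ is small enough, then on $[-R,R]$,
$$|v(0,\cdot)-v_1|\le2Ae^{-R^2/(A\delta)}\le e^{-C_3R^2}.$$
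If $|u(0,\cdot)|<e^{-C_3R^2}$ on $[-R,R]$, then $v_1$ would alternate at $n$ points, a contradiction. ∎

## 6. Proof of Theorem A

Constants now depend on $\Lambda$ and $T$. Write $B(x,r)=[x-r,x+r]$. For negative times, set $(\alpha,\beta,\gamma)=(1,0,0)$ and $\nu_t=\mathrm{Leb}$. Then $\nu_sQ_{s,t}=\nu_t$ for all $s<t\le T$.

### Kernel estimates

With $h=t-s$, for all $\lambda\ge0$ and $K\ge1$,
$$Q_{s,t}\big(x,\{y:|y-x|\ge\lambda\sqrt h\}\big)\le Ce^{-c\lambda^2}, \tag{6.1}$$
$$Q_{s,t}\big(x,B(y,\sqrt h/K)\big)\ge c_K\quad\text{if }|x-y|\le K\sqrt h. \tag{6.2}$$
Indeed, the exponential weight lies in $[e^{-\Lambda T},1]$, and the drift contributes at most $\Lambda\sqrt{Th}$. The martingale part is a time-changed Brownian motion with clock at most $\Lambda h$. This gives (6.1).

For (6.2), use Girsanov's theorem to replace the drift by $(y-x)/h$. The density has second moment bounded in terms of $K,\Lambda,T$. Under the new measure, the martingale part stays within $\sqrt h/K$ with probability bounded below. Now apply Cauchy–Schwarz.

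In particular, $\nu_t$ has full support, and $\nu_t(B(x,R))\le C(R+\sqrt{t^+})$.

**Lemma 6.1.** *There is $\kappa\ge1$ such that, for $0<r\le R$ and $t-R^2\le s\le t\le T$,*
$$\nu_s(B(x,R))\le C(R/r)^\kappa\,\nu_t(B(x,r)).$$

*Proof.* Chain (6.2) through the balls $B(x,2^{-j}R)$ at times $t-4^{-j}R^2$ until the radius is at most $r$, and take one more step to time $t$. For some $\kappa\ge1$ this gives
$$Q_{t-R^2,t}(z,B(x,r))\ge c(r/R)^\kappa\qquad(z\in B(x,R)). \tag{6.3}$$

Fix $t,x,r$, and put
$$F(R)=\sup_{t-R^2\le s\le t}\nu_s(B(x,R)),\qquad\Theta=\sup_{R\ge r}R^{-\kappa}F(R)\in(0,\infty).$$
Choose $R\ge r$ with $F(R)\ge\Theta R^\kappa/2$, and put $s_0=t-2R^2$. Decompose $\nu_{s_0}$ into dyadic annuli and use (6.1). For $K\ge2$,
$$F(R)\le\nu_{s_0}(B(x,KR))+C\sum_{j\ge0}e^{-c4^jK^2}F(2^{j+1}KR).$$
By the choice of $R$, we have $F(2^{j+1}KR)\le2(2^{j+1}K)^\kappa F(R)$. For a large constant $K$, the last term is therefore at most $F(R)/2$. Thus $\nu_{s_0}(B(x,KR))\ge F(R)/2$.

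Apply (6.2) from $s_0$ to $t-R^2$, and then (6.3). We obtain
$$\nu_t(B(x,r))\ge c(r/R)^\kappa F(R)\ge c'\Theta r^\kappa,$$
which is the assertion. ∎

### Time reversal for smooth coefficients

Assume temporarily that the extended coefficients are smooth with bounded derivatives. None of the constants $c,C,A$ below depends on these derivatives.

Let $p(t,\cdot)$ be the density of $\nu_t$. It is smooth, bounded above and away from zero, and has bounded derivatives. If $\varrho$ solves the forward equation, then $u=\varrho/p$ solves
$$u_t=\tfrac12\alpha u_{xx}+\big((\alpha p)_x/p-\beta\big)u_x .$$
So, for fixed $t$, a bounded solution $u(t-\cdot,\cdot)$ is harmonic for a diffusion running backwards from time $t$. Its kernels $\widehat Q_{t,s}$ satisfy
$$\nu_t(dy)\,\widehat Q_{t,s}(y,dx)=\nu_s(dx)\,Q_{s,t}(x,dy). \tag{6.4}$$

**Lemma 6.2.** *The reversed diffusion is $A$-regular with $A=A(\Lambda,T)$.*

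*Proof.* For a compact interval $B$, put $\phi(y)=\widehat Q_{t,s}(y,B)$. We first show that
$$\phi(y)\ge\min(\phi(y_1),\phi(y_2))\qquad(y_1<y<y_2).$$
Approximate $1_B$ from above by continuous trapezoidal functions $g$. Suppose $\widehat Q_{t,s}g-\theta$ had the sign pattern $+,-,+$ for a constant $\theta$. Then (2.1) would give three nonintersecting paths carrying that pattern to $g-\theta$, which is impossible. Pass to the limit.

Put $r=\sqrt{t-s}$, $I_-=[y-r,y]$ and $I_+=[y,y+r]$. It follows that $\phi(y)$ is at least the smaller of its $\nu_t$-averages on $I_\pm$. By (6.4),
$$\phi(y)\ge\min_\pm\frac{\int_BQ_{s,t}(x,I_\pm)\,\nu_s(dx)}{\nu_t(I_\pm)}. \tag{6.5}$$

Take $B=B(z,r)$ with $|z-y|\le4r$. By (6.2), the numerator is at least $c\nu_s(B)$. By (6.1) and Lemma 6.1 at the single time $s$, the denominator is at most
$$C\int e^{-c|x-z|^2/r^2}\nu_s(dx)\le C'\nu_s(B).$$
This proves (H2).

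Next take $B=B(y,\lambda r)$ with $\lambda\ge2$. By (6.5), (6.1) and Lemma 6.1,
$$1-\phi(y)\le\max_\pm\frac{\int_{B^c}Q_{s,t}(x,I_\pm)\,\nu_s(dx)}{\nu_t(I_\pm)}\le C\sum_{j\ge0}(2^j\lambda)^\kappa e^{-c4^j\lambda^2}\le Ce^{-c'\lambda^2}.$$
This gives (H1). ∎

Let $q(s,x;t,y)$ be the density of $Q_{s,t}$. In $(s,x)$ it is a positive solution of the backward equation for $s<t$. The Krylov–Safonov Harnack inequality [15, Chapter VII] gives, for $0<t\le T$,
$$q(0,x;t,y)\le Cq(-t,x';t,y)\qquad(|x-x'|\le\sqrt t).$$
Average over $x'$, integrate against $|\mu|(dx)$, and use $\int q(-t,x';t,y)\,dx'=p(t,y)$. For $u(t,\cdot)=d(\mu Q_t)/d\nu_t$ this yields
$$|u(t,\cdot)|\le C\|\mu\|_*/\sqrt t. \tag{6.6}$$

**Lemma 6.3.** *For fixed $A$ and $h$, the functions $|v|\le1$ that are harmonic on $[0,2h]\times\mathbb R$ for some $A$-regular diffusion are equicontinuous on $[0,h]\times\mathbb R$.*

*Proof.* Run independent copies from $(0,x)$ and $(0,y)$. By optional stopping, $|v(0,x)-v(0,y)|$ is at most twice the probability that they do not meet by time $h$.

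Given $k$ and $\lambda$, put $K=1+(2\lambda+1)^2$ and $h_j=K^{j-k}h$ for $0\le j\le k$. Suppose $|x-y|\le\sqrt{h_0}$. For $j<k$, by (H1), their distance at time $h_j$ is at most $\sqrt{h_{j+1}-h_j}$, except with probability at most $2Ae^{-\lambda^2/A}$. At such a distance, (H2) makes them cross by time $h_{j+1}$ with probability at least $A^{-2}$.

The probability of not meeting is thus at most
$$(1-A^{-2})^k+2kAe^{-\lambda^2/A}.$$
Choose $k$ large and then $\lambda$ large. The same argument applies at all starting times up to $h$. Equicontinuity in time follows from equicontinuity in space, the martingale property and (H1). ∎

### Measurable coefficients

Approximate the coefficients almost everywhere by smooth ones that satisfy (1.2) and equal $(1,0,0)$ for $t\le0$. The corresponding kernels $Q^j_{s,t}(x,\cdot)$ converge weakly to $Q_{s,t}(x,\cdot)$. To recall the standard argument, the laws are tight and satisfy Krylov's estimate
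$$E\int_0^T|f(t,Y_t)|\,dt\le C\|f\|_{L^2([0,T]\times\mathbb R)}$$
uniformly [14, Chapter 2]. This permits passage to the limit in the martingale problem and in the exponential weight. Uniqueness identifies the limit.

By (6.1), $\mu Q_t^j\to\mu Q_t$ and $\nu_t^j\to\nu_t$ vaguely. By (6.6) and Lemmas 6.2 and 6.3, a subsequence of the densities $u_j$ converges locally uniformly on $(0,T]\times\mathbb R$. The limit $u$ is continuous and satisfies $\mu Q_t=u(t,\cdot)\nu_t$.

**Proof of (a).** As $t\downarrow0$, $\mu Q_t\to\mu$ vaguely. So $u(t,\cdot)\not\equiv0$ for small $t$.

Suppose $u(t_1,\cdot)\not\equiv0$ and $0<t_2-t_1\le\delta_0t_2/2$. Apply Theorem C to $u_j(t_2-\cdot,\cdot)$ on $[0,t_2/2]\times\mathbb R$, normalized using (6.6). It bounds the maximum of $|u_j(t_2,\cdot)|$ on a fixed compact set from below, uniformly for large $j$. Hence $u(t_2,\cdot)\not\equiv0$. Iteration reaches every $t\le T$.

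By Theorem B(ii) on large intervals and Remark 4.1, $u(t,\cdot)$ vanishes identically on no interval. Since $\nu_t$ has full support, (a) follows.

**Proof of (b).** Apply Theorem B(i) and Remark 4.1 with time horizon $t/2$ and
$$M=\frac{C\|\mu\|_*}{\sqrt t},\qquad m\ge\frac{|\mu Q_t|(J)}{\nu_t(J)}\ge\frac{c\,|\mu Q_t|(J)}{|J|+\sqrt t}.$$
This bounds the number of zeros. The first inequality in (b) follows from continuity of $u$.

**Proof of (c).** The functional $\Sigma$ is lower semicontinuous under vague convergence, by [8, Lemma 2.2]. So (1.1) extends to our setting by smoothing the coefficients and truncating the measure. For $t>0$, full support of $\nu_t$ shows that $\Sigma(\mu Q_t)$ is the number of sign changes of $u(t,\cdot)$.

Take $J$ with no zero of $u(t,\cdot)$ at its endpoints. Choose a point in each of the finitely many components of $J\cap\{u(t,\cdot)\ne0\}$. For $s'<t$ close to $t$, the function $u$ keeps its sign at these points throughout $[s',t]$.

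Let $a<b$ be consecutive chosen points surrounding a zero $z$ without a sign change. Say $u>0$ at $a$ and $b$. By Lemma 2.4, the reversed diffusions from $(t,z)$ reach $\{a,b\}$ within time $t-s'$ with probability bounded below uniformly in $j$. If $u(s',\cdot)\ge0$ on $[a,b]$, optional stopping would give $u(t,z)=\lim u_j(t,z)>0$. Hence $u(s',\cdot)$ is negative somewhere in $(a,b)$.

Each such zero therefore contributes two additional sign changes at time $s'$. Apply (1.1) between $s$ and $s'$, and let $J$ increase to $\mathbb R$. ∎

**Proof of Corollary 1.1.** Use the method of images. Extend $\alpha,\gamma$ evenly and $\beta$ oddly, with period $2$. Extend $\mu$ with period $2$, oddly for killing and evenly for reflection, doubling endpoint atoms in the latter case. The extended evolution restricts to the given one, with the same endpoint convention. Its density $u(t,\cdot)$ has period $2$.

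By Theorem A(a), $L=\log(\|\mu\|/\|\mu Q_t\|)$ is finite. For an integer $R\ge1$, Theorem A(b) on $[0,2R]$ gives
$$R\,\Sigma(\mu Q_t)\le C(1+R^2/t+L).$$
Take $R=1+\lfloor\sqrt{Lt}\rfloor$. ∎

## 7. Parabolic equations and control

Let $a,b_0,b_1,b_2$ be real measurable functions of $(t,x)$, with $\Lambda^{-1}\le a\le\Lambda$ and $|b_i|\le\Lambda$. Consider strong solutions, with $u_t,u_x,u_{xx}\in L^2_{\rm loc}$, of
$$u_t=au_{xx}+b_1u_x+b_0u, \tag{7.1}$$
and weak solutions of
$$u_t=(au_x+b_2u)_x+b_1u_x+b_0u. \tag{7.2}$$
We use their continuous representatives.

**Corollary 7.1.** *Let $u$ solve (7.1) or (7.2) in $(0,T)\times I$, where $I$ is an open interval.*

*(a) Suppose $[t-h,t]\times4J$ lies in the domain, $|u|\le M$ there, and $m=\max_J|u(t,\cdot)|>0$. Then both conclusions of Theorem B hold for $u(t,\cdot)$, with $D=1+|J|^2/h+\log(M/m)$ and $C=C(\Lambda,T)$.*

*(b) For each $t$, either $u(t,\cdot)\equiv0$, or every zero $z$ is isolated and of finite order, meaning that $\max_{B(z,\rho)}|u(t,\cdot)|\ge\rho^N$ for some $N$ and all small $\rho$.*

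*(c) If $I=\mathbb R$, $u$ is bounded and $u(t,\cdot)\equiv0$, then $u$ vanishes at all earlier times.*

*Proof.* First take smooth coefficients on the whole line, equal to those of the heat equation for $t\le0$. The fundamental solution $\Gamma(t,x;s,y)\,dy$ satisfies (6.1) and (6.2), with time reversed. For (7.1), the proof is the one already given. For (7.2), use Aronson's bounds [3]: with $h=t-s$,
$$ch^{-1/2}e^{-C|x-y|^2/h}\le\Gamma(t,x;s,y)\le Ch^{-1/2}e^{-c|x-y|^2/h}.$$

Let $\varphi$ be the bounded solution equal to $1$ for $t\le0$. Then $c\le\varphi\le C$. The kernels $\Gamma(t,x;s,y)\varphi(s,y)\,dy/\varphi(t,x)$ define an $A$-regular diffusion in reversed time, with $A=A(\Lambda,T)$. The quotient $u/\varphi$ is harmonic for it. So Theorems B and C apply.

For measurable coefficients, approximate almost everywhere by smooth ones with the same bounds. On a slightly larger rectangle, solve the approximating equations with the parabolic boundary values of $u$. These solutions converge to $u$ locally uniformly. For (7.1), this follows from the Aleksandrov–Krylov maximum principle, since the error in the equation tends to zero in $L^2$. For (7.2), it follows from the energy and interior Hölder estimates; see [15, Chapters VI–VII]. The Hölder estimates also give local uniform convergence of a subsequence of the $\varphi_j$. Remark 4.1 proves (a).

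By (a), the interior of the zero set of $u(t,\cdot)$ is closed in $I$. So it is empty or all of $I$. If it is empty, (a) applies on every small interval and gives (b).

For (c), solve the approximating Cauchy problems with data $u(t_0,\cdot)$, where $t_0>0$. By (H1), their solutions differ on compact sets from the preceding solutions on $[-R,R]$ by an amount tending to zero as $R\to\infty$, uniformly in $j$. Thus they also converge locally uniformly to $u$. Iterate Theorem C as in the proof of Theorem A(a). ∎

**Corollary 7.2.** *Let $\mathcal E\subset(0,T)\times(0,1)$ have positive measure. Every solution of (7.2) on $(0,1)$ with zero Dirichlet data and initial data in $L^2$ satisfies*
$$\|u(T,\cdot)\|_\infty\le C(\Lambda,T,\mathcal E)\iint_{\mathcal E}|u|.$$
*Consequently, (7.2) is null controllable by bounded controls supported in $\mathcal E$.*

*Proof.* Extend $u$ oddly with period $2$, and reflect the coefficients accordingly. Put $S(t)=\|u(t,\cdot)\|_\infty$. The Gaussian upper bound gives $S(t)\le CS(s)<\infty$ for $0<s<t\le T$.

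The set $F$ of times whose sections satisfy $|\mathcal E_t|\ge|\mathcal E|/(2T)$ has positive measure. For $t\in F$, the function $|u(t,\cdot)|$ is at most twice its average on at least half of $\mathcal E_t$. Apply Corollary 7.1(a) to that subset, with $J=[0,1]$. For some $\theta\in(0,1)$ independent of $s,t$,
$$S(t)\le e^{C/(t-s)}\,\|u(t,\cdot)\|_{L^1(\mathcal E_t)}^\theta\,S(s)^{1-\theta}\qquad(0<s<t,\ t\in F).$$

We finish by the density-point method of Phung and Wang [18]. Choose a density point $t_*\in(0,T)$ of $F$ and $q\in(1-\theta,1)$. Put $t_k=t_*+\varepsilon q^k$. For small $\varepsilon$, the set $F$ fills at least half of the upper half of every $[t_{k+1},t_k]$. Choose $t$ in that part of $F$ with $\|u(t,\cdot)\|_{L^1(\mathcal E_t)}$ at most its average there. Writing $O=\iint_{\mathcal E}|u|$, we get
$$S(t_k)\le e^{Cq^{-k}}O^\theta S(t_{k+1})^{1-\theta}.$$
The $S(t_k)$ are bounded and $\sum_k((1-\theta)/q)^k<\infty$. Iteration gives $S(t_0)\le CO$, and hence $S(T)\le C'O$.

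The time-reversed adjoint of (7.2) has the same form. Null controllability follows by the usual Hahn–Banach duality. ∎
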